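\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Signed Configurations, Wasserstein Norms, and Minimal Matchings in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matching of red and blue points is minimal if no rearrangement of finitely many edges reduces their total length. Holroyd showed that two independent Poisson processes of equal intensity in $\R^d$ have a translation-invariant minimal matching when $d=1$ or $d\geq 3$, and asked what happens in the plane. Huesmann, Mattesini and Otto have since excluded the analogous planar matchings for all finite powers $\gamma>1$ of the length. We answer the original question: there is no invariant minimal matching in the Euclidean plane. For a general norm, one exists if and only if the norm is not strictly convex. In the strictly convex case we show more: almost surely, in every minimal matching, the edges of bounded length have density zero. We also treat point processes satisfying a fourth moment condition, for which existence is equivalent to finiteness of a Coulomb energy. The proofs regard the two colours as one signed measure and use the norm that the $1$-Wasserstein distance induces on such measures.
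\end{abstract}

\maketitle

\section{Introduction}

Let red and blue points in $\R^d$ form independent Poisson processes of intensity one. A perfect matching of the two colours is \emph{invariant} if its joint law with the points is unchanged by translations \cite{HPPS}. Its total length is infinite, so optimality is defined locally. A matching is \emph{minimal} if each finite set of its edges is a shortest matching of its endpoints \cite{Hol}. Replacing lengths by their $\gamma$th powers gives the \emph{$\gamma$-minimal} matchings \cite{HJW}.

Holroyd \cite{Hol} proved that invariant minimal matchings exist for $d=1$ and $d\geq3$ but not in a strip, and he left the plane as an open question. One reason for interest in this case is that the edges of a minimal planar matching do not cross. It is also the critical dimension. Every invariant planar matching has infinite mean edge length \cite{HPPS}, and the mean edge length in an optimal matching of $n$ points exceeds their spacing by a factor of order $\sqrt{\log n}$ \cite{AKT}. Such divergences do not by themselves decide the question, since they occur in a stronger form on the line. Later work settled the exponents on either side of $1$. In the plane, invariant $\gamma$-minimal matchings exist for $\gamma<1$ \cite{HJW} and do not exist for $1<\gamma<\infty$ \cite{HMO1,HMO2}. To our knowledge the case $\gamma=1$ has remained open.

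The purpose of this paper is to settle that case, and to identify the features of the norm and of the point processes on which the answer depends.

\subsection{Our contributions}

Lengths are measured in a fixed norm on $\R^2$. Invariant matchings may use additional randomness.

\subsubsection{Poisson processes}
Two independent planar Poisson processes of equal intensity have an invariant minimal matching if and only if the norm is not strictly convex (Theorem~\ref{thm:poisson}). In particular, the answer to Holroyd's question is no.

\subsubsection{Short edges}
For a strictly convex norm the obstruction is present in almost every realization. Fix $\ell$, and consider all minimal matchings that cover the points of a square of side $2L$. Uniformly over these matchings, only $o(L^2)$ of the points have a partner within distance $\ell$ (Theorem~\ref{thm:short}). No invariance is assumed of the matchings.

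\subsubsection{General point processes}
Let the pair of processes be ergodic and in general position, and let it satisfy the moment bounds \eqref{eq:moments}. Let $S$ be the spectral density of the difference of the two processes. For a strictly convex norm, an invariant minimal matching exists if and only if
\[
\int_{|\zeta|<1}\frac{S(\zeta)}{|\zeta|^2}\,d\zeta<\infty .
\]
This is also equivalent to the existence of an invariant matching with finite mean edge length (Theorem~\ref{thm:criterion}).

\subsubsection{Approximate minimality}
Call a matching \emph{$\Lambda$-minimal} if no finite rearrangement shortens the edges involved by a factor greater than $\Lambda$. For Poisson processes, invariant $\Lambda$-minimal matchings exist for each $\Lambda>1$, but they are forced to break the symmetry of the plane. Whatever the norm and however large $\Lambda$ is, no such matching is both ergodic and symmetric under $x\mapsto -x$ (Theorems~\ref{thm:symmetry} and~\ref{thm:poisson}).

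\subsection{Remark on the method}

We state our estimates in terms of Wasserstein norms, as studied by Bubenik and Elchesen \cite{BE}. The distance $W_1$ is unchanged when the same points are added to both of its arguments. Hence it is a norm of their difference, and this remains true when points may be discarded into a prescribed subset. They show that for $p>1$ the corresponding cancellation fails in a normed plane. So the exponent $1$, at which strict convexity of the cost is lost, has a linear structure that the larger exponents lack.

We use this structure twice. First, the Hahn--Banach theorem gives each minimal matching a globally Lipschitz potential $u$. Second, the signed configuration $\eta=\text{red}-\text{blue}$ can be split, relative to the complement of a square of side comparable to $L$, into a smooth part and a remainder of small norm. For Poisson processes the norm of $\eta$ has order $L^2\sqrt{\log L}$. An invariant potential, on the other hand, is nearly affine at large scales. After its affine part is removed, it pairs with $\eta$ to give only $o(L^2\sqrt{\log L})$. These two facts are compatible only if the affine part has the largest possible slope, and then all edges are parallel.

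\subsection{Related work}

The closest results are those of Huesmann, Mattesini and Otto \cite{HMO1,HMO2}. We follow their overall plan of contradicting a local form of the lower bound in \cite{AKT} by an upper bound of smaller order. Their upper bound comes from harmonic or $p$-harmonic approximation of optimal transport, which needs $\gamma>1$. The new step here is Theorem~\ref{thm:slope}, which takes its place.

The smooth approximation in Section~\ref{sec:norm} comes from \cite{CLPS,AST}, and the proof of the lower bound by Lipschitz truncation adapts \cite{AST,BL}. Exact asymptotics of the finite matching cost, including $\gamma=1$, were recently obtained in \cite{AGGT}; we need only its order. Averaging to produce invariant potentials is the Krylov--Bogolyubov argument, used for Busemann functions in \cite{DH}. The passage from finite mean length to minimality goes back to \cite{Hol}. Conditions of finite energy type are known to give finite transport cost \cite{HL,LY}, so the substance of our criterion is its necessity. For recent work on minimal matchings on the line, see \cite{AG}. We do not address the limiting exponent $\gamma=\infty$, or non-crossing matchings that are not minimal.

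\subsection{Organization of the paper}

Section~\ref{sec:background} fixes notation and states the results that we quote. Section~\ref{sec:potentials} constructs potentials and their invariant limits. Section~\ref{sec:norm} estimates the Wasserstein norm of the signed configuration. Section~\ref{sec:slope} bounds the slope of an invariant potential from below. Section~\ref{sec:matchings} deduces the results on matchings.

\section{Background and notation}\label{sec:background}

Throughout, $c$ and $C$ denote positive constants that may change from line to line. They may depend on the norm, on the law of the points and on the parameter $\Lambda$, but not on any length scale.

\subsection{Norms and Lipschitz functions}

Fix a norm $\norm{\cdot}$ on $\R^2$ with dual norm $\norm{\cdot}_*$. Lengths and Lipschitz constants refer to $\norm{\cdot}$, and $|\cdot|$ is the Euclidean norm. The norm is \emph{strictly convex} if its unit sphere contains no segment. In that case, nonzero vectors with $\norm{x+y}=\norm{x}+\norm{y}$ are positive multiples of each other.

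Let $Q_L=[-L,L]^2$, and let $A_L$ be the complement of its interior. Fix a smooth $\chi:\R^2\to[0,1]$ that equals $1$ on $Q_1$ and vanishes on $A_2$. Put $\chi_L(x)=\chi(x/L)$.

For $f\in C^1(\R^2)$ we have the pointwise inequality \cite{BH}
\begin{equation}\label{eq:maximal}
|f(x)-f(y)|\leq C|x-y|\big(G(x)+G(y)\big),
\end{equation}
where $G(z)$ is the supremum of the averages of $|\nabla f|$ over discs with centre $z$ and radius at most $2|x-y|$.

\subsection{Wasserstein norms}

Let $A\subset\R^2$ be closed and nonempty, and let $\alpha,\beta$ be finite sums of point masses. Then $W_1(\alpha,\beta)$ is the least total length of a matching of $\alpha$ with $\beta$ in which any point may instead be joined to $A$. By \cite{BE}, it depends only on $\alpha-\beta$. It extends to a norm $\norm{\cdot}_{W_1}$ on the space $V(\R^2,A)$ of finitely supported signed measures modulo those supported on $A$. Writing $\pair{\varphi}{\mu}=\int\varphi\,d\mu$, Kantorovich--Rubinstein duality \cite{BE2} states that
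\begin{equation}\label{eq:KR}
W_1(\alpha,\beta)=\max\{\pair{\varphi}{\alpha-\beta}:\ \Lip(\varphi)\leq1,\ \varphi|_A=0\}.
\end{equation}
If $A=\{0\}$ and $\alpha,\beta$ have equal mass, then $W_1(\alpha,\beta)$ is the length of a shortest perfect matching. A locally finite signed configuration $\eta$ defines an element of $V(\R^2,A_L)$, whose norm we denote by $W_L(\eta)$.

We use the Hahn--Banach theorem in the form of Mazur and Orlicz \cite{MO}. Let $p$ be a sublinear functional on a real vector space, let $\mu_i$ be vectors, and let $c_i$ be real numbers. Suppose that $\sum a_ic_i\leq p(\sum a_i\mu_i)$ for all finitely supported $a_i\geq0$. Then some linear functional $U\leq p$ satisfies $U(\mu_i)\geq c_i$ for all $i$.

\subsection{Point processes}

We identify a locally finite set with its counting measure, and give counting measures the vague topology. See \cite{Kal} for this topology and for the ergodic theorem over the squares $Q_L$.

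\begin{definition}
Let $R$ and $B$ be disjoint simple point processes on $\R^2$ of intensity one, and put $\eta=R-B$. The pair $(R,B)$ is \emph{admissible} if its law is invariant and ergodic under translations and, for all real Schwartz functions $f$,
\begin{equation}\label{eq:moments}
\E\pair{f}{\eta}^2\leq C\int f^2,\qquad
\E\pair{f}{\eta}^4\leq C\big(\E\pair{f}{\eta}^2\big)^2+C\int f^4 .
\end{equation}
It is in \emph{general position} if almost surely no two red--blue segments with four distinct endpoints are parallel.
\end{definition}

By invariance and the first bound, there is a bounded function $S\geq0$ such that
\[
\E\pair{f}{\eta}^2=(2\pi)^{-2}\int|\hat f(\zeta)|^2S(\zeta)\,d\zeta,
\qquad \hat f(\zeta)=\int e^{-i\zeta\cdot x}f(x)\,dx .
\]
We call $\En=\int_{|\zeta|<1}S(\zeta)|\zeta|^{-2}\,d\zeta$ the \emph{Coulomb energy} of the pair. From now on, $(R,B)$ is an admissible pair.

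\begin{examples}\label{ex:poisson}
(1) For independent Poisson processes, the second and fourth cumulants of $\pair{f}{\eta}$ are $2\int f^2$ and $2\int f^4$. The pair is admissible and in general position. Here $S=2$, so $\En=\infty$.

(2) More generally, H\"older's inequality gives \eqref{eq:moments} whenever the reduced cumulant measures of $\eta$ of orders two and four have finite total variation. Then $S$ is continuous, and $\En=\infty$ unless $S(0)=0$, that is, unless $\eta$ is hyperuniform.
\end{examples}

\subsection{Matchings}

A \emph{matching} is a set $M\subset R\times B$ of \emph{edges}, no two of which share an endpoint. It is \emph{perfect} if it covers all points. For $\Lambda\geq1$, it is \emph{$\Lambda$-minimal} if
\begin{equation}\label{eq:minimal}
\sum_{i=1}^n\norm{r_i-b_i}\leq\Lambda\sum_{i=1}^n\norm{r_i-b_{\pi(i)}}
\end{equation}
for all distinct edges $(r_1,b_1),\dots,(r_n,b_n)$ and all permutations $\pi$. When $\Lambda=1$ we say \emph{minimal}. The exponent $\gamma$ will not appear again.

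An \emph{invariant matching} is a random perfect matching $M$ such that the law of $(R,B,M)$ is translation invariant. Its \emph{mean edge length} is the expected total length of the edges with red endpoint in $[0,1]^2$. By the mass transport principle, blue endpoints give the same value.

\section{Potentials}\label{sec:potentials}

In this section we encode minimality by a single Lipschitz function. We then pass to invariant limits of such functions and define their slope.

\subsection{Potentials of a matching}

\begin{definition}
A \emph{$\Lambda$-potential} for $M$ is a $\Lambda$-Lipschitz function $u:\R^2\to\R$ with $u(0)=0$ and $u(r)-u(b)\geq\norm{r-b}$ for all $(r,b)\in M$.
\end{definition}

A $1$-potential increases at unit rate along each edge, from the blue end to the red end.

\begin{proposition}\label{prop:potential}
A matching is $\Lambda$-minimal if and only if it has a $\Lambda$-potential.
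\end{proposition}

\begin{proof}
If $u$ is a $\Lambda$-potential, then \eqref{eq:minimal} follows because $\sum_i(u(r_i)-u(b_{\pi(i)}))$ does not depend on $\pi$.

Conversely, let $M$ be $\Lambda$-minimal. For $e=(r_e,b_e)\in M$, put $\mu_e=\delta_{r_e}-\delta_{b_e}\in V(\R^2,\{0\})$. Let $(a_e)$ be a finitely supported family of nonnegative integers. A shortest perfect matching of $\sum a_e\delta_{r_e}$ with $\sum a_e\delta_{b_e}$ is a directed multigraph on $M$ in which $e$ has in-degree and out-degree $a_e$. This multigraph is a union of simple cycles, with loops allowed. Applying \eqref{eq:minimal} to each cycle gives
\[
\sum a_e\norm{r_e-b_e}\leq\Lambda\Big\lVert\sum a_e\mu_e\Big\rVert_{W_1}.
\]
By homogeneity and continuity, this holds for real $a_e\geq0$. The Mazur--Orlicz theorem gives a linear functional $U\leq\Lambda\norm{\cdot}_{W_1}$ with $U(\mu_e)\geq\norm{r_e-b_e}$. Take $u(x)=U(\delta_x)$.
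\end{proof}

\subsection{Invariant lifts}

Let $\Omega_\Lambda$ be the set of quadruples $\omega=(R,B,M,u)$ of the following kind. The entries $R$ and $B$ are locally finite counting measures on $\R^2$. The entry $M$ is a counting measure on $\R^2\times\R^2$ whose marginals are at most $R$ and $B$; we call its atoms edges. The entry $u$ is a $\Lambda$-potential for $M$. When $R$ and $B$ are simple, $M$ is a matching.

We use the vague topology for measures and locally uniform convergence for $u$. The defining conditions are closed, so $\Omega_\Lambda$ is a Polish space. The plane acts continuously on it by
\[
\theta_x\omega=\big(R-x,\ B-x,\ M-(x,x),\ u(x+\cdot)-u(x)\big).
\]

\begin{definition}
A \emph{lift} is a translation-invariant probability measure on $\Omega_\Lambda$ under which $(R,B)$ has the given admissible law.
\end{definition}

Let $P_{\omega,L}$ be the law of $\theta_x\omega$ for $x$ uniform in $Q_L$. Call a realization of $(R,B)$ \emph{typical} if two conditions hold as $L\to\infty$. First, the law of $(R-x,B-x)$, for $x$ uniform in $Q_L$, converges weakly to the given law. Second, for each integer $K$, the average of $R(x+Q_1)\mathbf 1\{R(x+Q_1)>K\}$ over $x\in Q_L$ converges to its expectation. By the ergodic theorem, almost every realization is typical.

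\begin{lemma}\label{lem:lift}
Let $(R,B)$ be a typical realization, let $\omega_n=(R,B,M_n,u_n)\in\Omega_\Lambda$, and let $L_n\to\infty$. Then a subsequence of $P_{\omega_n,L_n}$ converges weakly to a lift.
\end{lemma}

\begin{proof}
The $(R,B)$-marginals converge, so they are tight. The preimage in $\Omega_\Lambda$ of a compact set of pairs $(R,B)$ is compact. Indeed, $M$ is dominated by its marginals, and the Arzel\`a--Ascoli theorem applies to $u$. Hence the measures $P_{\omega_n,L_n}$ are tight. A fixed translation changes $P_{\omega_n,L_n}$ by $O(1/L_n)$ in total variation, so every limit point is invariant.
\end{proof}

We will pass to the limit using the portmanteau theorem and the following two facts about a vaguely convergent sequence of counting measures. Each atom of the limit is a limit of atoms, and each limit of atoms is an atom of the limit.

\subsection{The slope}

Let $\mathcal I$ be the $\sigma$-field of translation-invariant events in $\Omega_\Lambda$. The next lemma is the Lipschitz case of the ergodic theorem for cocycles \cite{BD}.

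\begin{lemma}\label{lem:slope}
Under any lift there is an $\mathcal I$-measurable vector $\xi$, with $\norm{\xi}_*\leq\Lambda$, such that $\E[u(y)\mid\mathcal I]=\xi\cdot y$ for each $y$ and, almost surely,
\[
u(x)=\xi\cdot x+o(|x|)\qquad\text{as }|x|\to\infty .
\]
\end{lemma}

\begin{proof}
We have $u(y+z)=u(y)+u(z)\circ\theta_y$. By Birkhoff's theorem for $\theta_y$, the ratio $u(ny)/n$ converges almost surely and in $L^1$ to some $a(y)$. Since $u$ is Lipschitz, this limit is unchanged by every translation of $\omega$. Thus $a(y)$ is $\mathcal I$-measurable, and $a(y)=\E[u(y)\mid\mathcal I]$. The cocycle identity shows that $a$ is additive on $\mathbb Q^2$. It is also $\Lambda$-Lipschitz, so $a(y)=\xi\cdot y$ with $\norm{\xi}_*\leq\Lambda$. Almost surely, the $\Lambda$-Lipschitz functions $y\mapsto u(ty)/t$ converge to $\xi\cdot y$ at every rational point as $t\to\infty$. They therefore converge locally uniformly.
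\end{proof}

We call $\xi$ the \emph{slope}.

\section{The Wasserstein norm of the signed configuration}\label{sec:norm}

In this section we replace $\eta$ by the divergence of a smooth field, with an error of small Wasserstein norm. Only the point processes are involved.

\subsection{Linearization}

Let $p_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$. For $L\geq2$, define
\[
k_L=\int_1^{L^2}p_t\,dt,\qquad h_L=k_L*\eta,\qquad \sigma(L)^2=\E|\nabla h_L(0)|^2 .
\]
The kernel $k_L$ is a Schwartz function, so $h_L$ is a smooth stationary field. It satisfies $-\Delta h_L=(p_1-p_{L^2})*\eta$.

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}
\item The function $\sigma$ is nondecreasing, and $\sigma(2L)\leq\sigma(L)+C$. It is bounded if and only if $\En<\infty$.
\item We have $\E h_L(0)^2\leq CL^2$ and $\E|\nabla h_L(0)|^4\leq C(1+\sigma(L)^4)$.
\item There is a random variable $Z_L\geq0$ with $\E Z_L\leq CL^2$ such that, almost surely, every Lipschitz function $\varphi$ vanishing on $A_{2L}$ satisfies
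\[
\Big|\pair{\varphi}{\eta}-\int\nabla\varphi\cdot\nabla h_L\Big|\leq Z_L\Lip(\varphi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Taking Fourier transforms gives
\[
\sigma(L)^2=(2\pi)^{-2}\int\big(e^{-|\zeta|^2}-e^{-L^2|\zeta|^2}\big)^2\,\frac{S(\zeta)}{|\zeta|^2}\,d\zeta .
\]
The integrand increases with $L$, and monotone convergence gives the last assertion. The $L^2$ norm of $(e^{-L^2|\zeta|^2}-e^{-4L^2|\zeta|^2})/|\zeta|$ is finite and independent of $L$. Since $S$ is bounded, the triangle inequality gives $\sigma(2L)\leq\sigma(L)+C$.

(2) By scaling, $\norm{p_t}_{L^2}=Ct^{-1/2}$ and $\norm{\nabla p_t}_{L^4}=Ct^{-5/4}$. Hence $\norm{k_L}_{L^2}\leq CL$ and $\norm{\nabla k_L}_{L^4}\leq C$. Now apply \eqref{eq:moments} to $k_L$ and to its partial derivatives.

(3) Integration by parts gives
\[
\pair{\varphi}{\eta}-\int\nabla\varphi\cdot\nabla h_L=\pair{\varphi-p_1*\varphi}{\eta}+\int\varphi\,(p_{L^2}*\eta).
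\]
We have $|\varphi|\leq CL\Lip(\varphi)$ and $|\varphi-p_1*\varphi|\leq q\Lip(\varphi)$, where
\[
q(x)=\int p_1(y)\norm{y}\big(\mathbf 1_{Q_{2L}}(x)+\mathbf 1_{Q_{2L}}(x-y)\big)\,dy .
\]
So we may take $Z_L=\pair{q}{R+B}+CL\int_{Q_{2L}}|p_{L^2}*\eta|$. Its mean is at most $CL^2$, because $\int q\leq CL^2$ and $\E|p_{L^2}*\eta(x)|\leq C\norm{p_{L^2}}_{L^2}\leq C/L$.
\end{proof}

\subsection{The order of the norm}

\begin{proposition}\label{prop:order}
We have $\E W_{2L}(\eta)\leq CL^2(1+\sigma(L))$. If $\En=\infty$, then for all large $L$,
\[
\Prob\big(W_{2L}(\eta)\geq cL^2\sigma(L)\big)\geq c .
\]
\end{proposition}

\begin{proof}
Write $h=h_L$ and $\sigma=\sigma(L)$. Let $Y$ be the supremum of $\int\nabla\varphi\cdot\nabla h$ over all $1$-Lipschitz $\varphi$ vanishing on $A_{2L}$. By \eqref{eq:KR} and Lemma~\ref{lem:linear}(3), $|W_{2L}(\eta)-Y|\leq Z_L$. Also $0\leq Y\leq C\int_{Q_{2L}}|\nabla h|$, so
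\begin{equation}\label{eq:second}
\E Y^2\leq CL^4\sigma^2 .
\end{equation}
This proves the upper bound.

Now let $\En=\infty$, so that $\sigma\to\infty$. Let $H$ be the Hardy--Littlewood maximal function of $|\nabla h|\mathbf 1_{Q_{14L}}$. The maximal theorem in $L^4$ and Lemma~\ref{lem:linear}(2) give $\E\int H^4\leq CL^2\sigma^4$ for large $L$.

For $\lambda>0$, let $D=\{x\in Q_{2L}:H(x)\leq\lambda\}$. By \eqref{eq:maximal}, $h|_D$ is $C\lambda$-Lipschitz. Extend it to a $C\lambda$-Lipschitz function $g$ on $\R^2$, taking $g=0$ if $D$ is empty. The function $\varphi=\chi_L\,(g-g(0))$ is $C\lambda$-Lipschitz and vanishes on $A_{2L}$. We have
\[
\int\nabla\varphi\cdot\nabla h=\int\chi_L\nabla g\cdot\nabla h-\int h\operatorname{div}\big((g-g(0))\nabla\chi_L\big).
\]
The divergence is at most $C\lambda/L$ in absolute value. Almost everywhere on $D$ we have $\nabla g=\nabla h$. Almost everywhere on $Q_{2L}\setminus D$, both $|\nabla g|$ and $|\nabla h|$ are at most $CH$, and $H^2\leq\lambda^{-2}H^4$. Therefore
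\[
C\lambda Y\geq\int_{Q_L}|\nabla h|^2-\frac{C}{\lambda^2}\int H^4-\frac{C\lambda}{L}\int_{Q_{2L}}|h| .
\]
Taking expectations gives $C\lambda\,\E Y\geq L^2(4\sigma^2-C\sigma^4\lambda^{-2}-C\lambda)$. Choose $\lambda=K\sigma$ with $K$ a large constant. Since $\sigma\to\infty$, we obtain $\E Y\geq cL^2\sigma$ for large $L$.

By \eqref{eq:second} and the Paley--Zygmund inequality, $\Prob(Y\geq cL^2\sigma)\geq c$. Finally, $Z_L/(L^2\sigma)\to0$ in probability.
\end{proof}

\section{Slopes of invariant potentials}\label{sec:slope}

We now prove the main estimate. It holds for every norm and every $\Lambda\geq1$.

\begin{theorem}\label{thm:slope}
Suppose that $\En=\infty$. Under any lift, $\norm{\xi}_*\geq1$ almost surely on the event that $M$ is perfect.
\end{theorem}

\begin{proof}
Suppose not. Then for some $\kappa>0$, the invariant event
\[
\{M\text{ is perfect and }\norm{\xi}_*\leq1-\kappa\}
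\]
has positive probability. Condition on it. The new law is invariant. Its $(R,B)$-marginal is invariant and absolutely continuous with respect to the given ergodic law, and hence equals that law. So we may assume that the event has probability one.

Put $v(x)=u(x)-\xi\cdot x$. Then $\Lip(v)\leq C$, $v(0)=0$, and
\begin{equation}\label{eq:gain}
v(r)-v(b)\geq\kappa\norm{r-b}\qquad\text{for all }(r,b)\in M .
\end{equation}
Define
\[
\delta(t)=t^{-1}\max_{Q_t}|v|,\qquad \eps(t)=\big(\E\delta(t)^2\big)^{1/2}.
\]
The variables $\delta(t)$ are uniformly bounded, and they tend to $0$ almost surely by Lemma~\ref{lem:slope}. Hence $\eps(t)\to0$ as $t\to\infty$.

Let $m(L)$ be the total length of the edges having an endpoint in $Q_L$. Since $M$ is perfect, every compactly supported $\varphi$ satisfies
\begin{equation}\label{eq:edgesum}
\pair{\varphi}{\eta}=\sum_{(r,b)\in M}\big(\varphi(r)-\varphi(b)\big).
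\end{equation}
By \eqref{eq:KR}, it follows that $W_L(\eta)\leq m(L)$. We will show that
\begin{equation}\label{eq:goal}
\frac{m(L)}{L^2\sigma(L)}\longrightarrow0\quad\text{in probability}.
\end{equation}
Since $\sigma(2L)/\sigma(L)\to1$, this contradicts Proposition~\ref{prop:order}.

\smallskip
\emph{Step 1: a crude bound.} Suppose that an edge has one endpoint in $Q_L$ and the other on $\partial Q_t$, where $t>2L$. Its length is at least $ct$, so \eqref{eq:gain} gives $c\kappa t\leq2t\delta(t)$. This is impossible once $L$ is large. Thus there is an almost surely finite $L_0$ such that, for $L\geq L_0$, every edge with an endpoint in $Q_L$ lies in $Q_{2L}$. By the ergodic theorem, we may enlarge $L_0$ so that also $(R+B)(Q_L)\leq CL^2$. Hence
\begin{equation}\label{eq:crude}
m(L)\leq CL^3\qquad(L\geq L_0).
\end{equation}

\smallskip
\emph{Step 2: a Caccioppoli inequality.} Let $L\geq L_0$, and let $(r,b)$ be an edge with an endpoint in $Q_{2L}$. It lies in $Q_{4L}$, where $|v|\leq4L\delta(4L)$. We have
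\begin{align*}
\chi_L(r)v(r)-\chi_L(b)v(b)
&=\chi_L(r)\big(v(r)-v(b)\big)+v(b)\big(\chi_L(r)-\chi_L(b)\big)\\
&=\chi_L(b)\big(v(r)-v(b)\big)+v(r)\big(\chi_L(r)-\chi_L(b)\big).
\end{align*}
By \eqref{eq:gain} and $\Lip(\chi_L)\leq C/L$, this quantity is at least
\[
\big(\kappa\max\{\chi_L(r),\chi_L(b)\}-C\delta(4L)\big)\norm{r-b}.
\]
Edges with no endpoint in $Q_{2L}$ contribute nothing to \eqref{eq:edgesum} for $\varphi=\chi_Lv$. Summing over the edges, we get
\[
\kappa\,m(L)\leq\pair{\chi_Lv}{\eta}+C\delta(4L)\,m(2L).
\]
Enlarge $L_0$ so that $C\delta(4L)\leq\kappa/16$ for all $L\geq L_0$, and iterate this inequality. By \eqref{eq:crude}, $16^{-j}m(2^jL)\to0$ as $j\to\infty$. Therefore
\begin{equation}\label{eq:series}
m(L)\leq\frac1\kappa\sum_{j\geq0}16^{-j}\,\big|\pair{\chi_{2^jL}\,v}{\eta}\big|\qquad(L\geq L_0).
\end{equation}

\smallskip
\emph{Step 3: the pairing with $\eta$.} We claim that
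\begin{equation}\label{eq:pairing}
\E\big|\pair{\chi_Lv}{\eta}\big|=o\big(L^2\sigma(L)\big).
\end{equation}
No independence between $v$ and $\eta$ will be used.

Fix a smooth probability density $\rho$ supported in $Q_1$. For $1\leq a\leq L$, put $\rho_a=a^{-2}\rho(\cdot/a)$ and $w=v*\rho_a$. Since $|v-w|\leq Ca$, we have
\[
\E\big|\pair{\chi_L(v-w)}{\eta}\big|\leq Ca\,\E(R+B)(Q_{2L})\leq CaL^2 .
\]
Next,
\[
\nabla w(x)=\int\big(v(x-y)-v(x)\big)\nabla\rho_a(y)\,dy .
\]
The slope is translation invariant, so $v(x+\cdot)-v(x)$ is the function $v$ associated with $\theta_x\omega$. Thus $|\nabla w(x)|\leq C\,\delta(a)\circ\theta_x$. Moreover, $|w|\leq3L\delta(3L)$ on $Q_{2L}$. It follows that $\varphi=\chi_Lw$ vanishes on $A_{2L}$ and satisfies
\[
|\nabla\varphi(x)|\leq C\big(\delta(a)\circ\theta_x+\delta(3L)\big).
\]
In particular, $\Lip(\varphi)\leq C$. Lemma~\ref{lem:linear}(3), the Cauchy--Schwarz inequality and invariance of the lift now give
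\[
\E|\pair{\varphi}{\eta}|\leq CL^2+\int_{Q_{2L}}\E\big[|\nabla\varphi|\,|\nabla h_L|\big]
\leq CL^2+CL^2\sigma(L)\big(\eps(a)+\eps(3L)\big).
\]
Since $\sigma(L)\to\infty$, we conclude that
\[
\limsup_{L\to\infty}\frac{\E|\pair{\chi_Lv}{\eta}|}{L^2\sigma(L)}\leq C\eps(a).
\]
Letting $a\to\infty$ proves \eqref{eq:pairing}.

\smallskip
\emph{Step 4: conclusion.} By \eqref{eq:pairing} and Lemma~\ref{lem:linear}(1), the expectation of the series in \eqref{eq:series} is at most
\[
o(1)\,L^2\sum_{j\geq0}4^{-j}\big(\sigma(L)+Cj\big)=o\big(L^2\sigma(L)\big).
\]
Since $\Prob(L<L_0)\to0$, Markov's inequality gives \eqref{eq:goal}.
\end{proof}

\section{Minimal matchings}\label{sec:matchings}

In this section we derive the results stated in the introduction.

\subsection{Short edges}

We first show that, for a strictly convex norm, the extreme slope leaves no room for edges.

\begin{lemma}\label{lem:rigid}
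Let the norm be strictly convex and let $(R,B)$ be in general position. If $\norm{\xi}_*=1$ almost surely under a lift to $\Omega_1$, then $M$ is almost surely empty.
\end{lemma}

\begin{proof}
By strict convexity, there is a unique unit vector $e$ with $\xi\cdot e=1$. It depends continuously on $\xi$, so it is $\mathcal I$-measurable. Approximating $e$ by simple $\mathcal I$-measurable vectors, we obtain from Lemma~\ref{lem:slope} that
\[
\E[u(x+e)-u(x)\mid\mathcal I]=\xi\cdot e=1
\]
for each $x$. But $u(x+e)-u(x)\leq1$. Hence, almost surely, $u(x+e)-u(x)=1$ for all rational $x$, and then for all $x$. For every edge $(r,b)$, it follows that
\[
\norm{e}+\norm{r-b}=u(r+e)-u(b)\leq\norm{e+(r-b)}.
\]
By strict convexity, $r-b$ is a positive multiple of $e$. So all edges are parallel, and by general position there is at most one. A translation-invariant set of at most one point is almost surely empty.
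\end{proof}

For a realization of $(R,B)$, consider all minimal matchings that cover every point in $Q_L$. Let $N(L,\ell)$ be the largest number of edges of length at most $\ell$, with red endpoint in $Q_L$, that occurs in any of them.

\begin{theorem}\label{thm:short}
Let the norm be strictly convex. Let $(R,B)$ be in general position, with $\En=\infty$. Then almost surely $N(L,\ell)/L^2\to0$ as $L\to\infty$, for every $\ell<\infty$.
\end{theorem}

\begin{proof}
Fix a typical realization. Suppose that there are $\beta>0$, $L_n\to\infty$ and minimal matchings $M_n$ covering the points of $Q_{L_n}$, such that $M_n$ has at least $\beta L_n^2$ edges of length at most $\ell$ with red endpoint in $Q_{L_n}$. Choose $1$-potentials $u_n$ by Proposition~\ref{prop:potential}, and put $\omega_n=(R,B,M_n,u_n)$. By Lemma~\ref{lem:lift}, we may assume that $P_n=P_{\omega_n,L_n}$ converges to a lift $P$.

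\emph{The limit has edges.} Let $F$ be the closed event that some edge of length at most $\ell$ has its red endpoint in $Q_1$. Let $\nu_n(x)$ be the number of edges of $M_n$ of length at most $\ell$ with red endpoint in $x+Q_1$. Then $\int_{Q_{L_n}}\nu_n\geq\beta L_n^2$ and $\nu_n(x)\leq R(x+Q_1)$. By typicality, there is a $K$ such that, for large $n$, the set where $R(x+Q_1)>K$ contributes at most $\beta L_n^2/2$ to this integral. So $\nu_n>0$ on a subset of $Q_{L_n}$ of area at least $\beta L_n^2/(2K)$. Therefore
\[
P(F)\geq\limsup_n P_n(F)\geq\beta/(8K)>0 .
\]

\emph{The limit has slope of norm one.} For positive integers $s$ and $T$, let $G_{s,T}$ be the event that every red or blue point $x$ in the interior of $Q_s$ has one of the following properties:
\begin{itemize}
\item $x$ is an endpoint of an edge of length at most $T$;
\item there is a $y\in\R^2$ with $|u(x)-u(y)|=\norm{x-y}=T$.
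\end{itemize}
This event is closed. An endpoint of an edge longer than $T$ has the second property, with $y$ on that edge. Thus $\theta_z\omega_n\in G_{s,T}$ whenever $z+Q_s\subset Q_{L_n}$. It follows that $P(G_{s,T})=1$ for all $s$ and $T$.

An unmatched point therefore has the second property for every $T$. By Lemma~\ref{lem:slope}, this implies $T\leq\norm{\xi}_*T+o(T)$, so $\norm{\xi}_*\geq1$. If there is no unmatched point, Theorem~\ref{thm:slope} gives the same conclusion. Since $\Lambda=1$, we have $\norm{\xi}_*=1$ almost surely under $P$.

By Lemma~\ref{lem:rigid}, $M$ is then empty almost surely. This contradicts $P(F)>0$.
\end{proof}

\subsection{The energy criterion}

\begin{theorem}\label{thm:criterion}
Let the norm be strictly convex, and let $(R,B)$ be admissible and in general position. The following are equivalent.
\begin{enumerate}
\item There is an invariant minimal matching.
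\item There is an invariant matching with finite mean edge length.
\item The Coulomb energy $\En$ is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1\Rightarrow3)$ Let $M$ be an invariant minimal matching. For large $\ell$, the red endpoints of the edges of length at most $\ell$ form an invariant process of positive intensity. By the ergodic theorem, they have positive density with positive probability. Theorem~\ref{thm:short} then excludes $\En=\infty$.

$(2\Rightarrow3)$ For any perfect matching, $W_L(\eta)$ is at most the total length of the edges with an endpoint in $Q_L$. So (2) implies $\E W_L(\eta)\leq CL^2$. By Proposition~\ref{prop:order}, this excludes $\En=\infty$.

$(3\Rightarrow1\text{ and }2)$ By Lemma~\ref{lem:linear}(1) and Proposition~\ref{prop:order}, $\E W_L(\eta)\leq CL^2$ for large $L$. By Fatou's lemma, we can fix a typical realization, a number $K$ and a sequence $L_n\to\infty$ with $W_{L_n}(\eta)\leq KL_n^2$.

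Take an optimal matching relative to $A_{L_n}$, and a maximizer $\varphi_n$ in \eqref{eq:KR}. Let $M_n$ consist of the pairs with both ends in the interior of $Q_{L_n}$. Equality in \eqref{eq:KR} forces $\varphi_n(r)-\varphi_n(b)=\norm{r-b}$ on each pair. So $u_n=\varphi_n-\varphi_n(0)$ is a $1$-potential for $M_n$. Put $\omega_n=(R,B,M_n,u_n)$, and let $P$ be a limiting lift given by Lemma~\ref{lem:lift}.

Let $E_T$ be the closed event that every point in the interior of $Q_1$ is an endpoint of an edge of length at most $T$. At most $2KL_n^2/T$ points belong to pairs longer than $T$. A point joined to $A_{L_n}$ by a pair of length at most $T$ lies within distance $T$ of $\partial Q_{L_n}$. Hence
\[
P(E_T)\geq\limsup_n P_{\omega_n,L_n}(E_T)\geq1-2K/T .
\]
Letting $T\to\infty$ and using invariance, we see that $M$ is perfect almost surely under $P$. It is minimal by Proposition~\ref{prop:potential}.

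Finally, the total length of the edges with red endpoint in the interior of $Q_1$ is a lower semicontinuous function on $\Omega_1$. Its mean under $P_{\omega_n,L_n}$ is at most $K$, so its mean under $P$ is at most $K$.
\end{proof}

\subsection{Approximately minimal matchings}

The next result needs neither strict convexity nor general position.

\begin{theorem}\label{thm:symmetry}
Suppose that $\En=\infty$, and let $\Lambda\geq1$. There is no invariant $\Lambda$-minimal matching $M$ such that the law of $(R,B,M)$ is ergodic under translations and invariant under $x\mapsto-x$.
\end{theorem}

\begin{proof}
Suppose that there is one, and write $X=(R,B,M)$. Fix a realization of $X$ for which $(R,B)$ is typical and the empirical laws of the translates of $X$ converge to the law of $X$. Choose a $\Lambda$-potential for this realization. Lemma~\ref{lem:lift} then gives a lift under which $X$ has its original law.

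Let $\bar u_X=\E[u\mid X]$. The $\Lambda$-potentials of $M$ form a compact convex set, so $\bar u_X$ is one of them. Invariance of the lift gives, for each $x$,
\[
\bar u_{\theta_xX}=\bar u_X(x+\cdot)-\bar u_X(x)\quad\text{almost surely}.
\]
Thus the law of $(X,\bar u_X)$ is a lift. Its slope is an invariant function of $X$, so by ergodicity it is a constant $\xi$.

Let $-X$ denote the reflected configuration, which has the same law as $X$. The function $x\mapsto\bar u_{-X}(-x)$ is also a $\Lambda$-potential for $M$. It satisfies the same translation identity, and its slope is $-\xi$. The average of the two potentials defines a lift in which $M$ is perfect and the slope is zero. This contradicts Theorem~\ref{thm:slope}.
\end{proof}

\subsection{Poisson processes}

To complete the picture for Poisson processes we need one construction. It is based on the bracket matching of the line; see \cite{HPPS}.

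\begin{lemma}\label{lem:cone}
Let $\mathcal C\subset\R^2$ be a convex cone with nonempty interior. Two independent Poisson processes of equal intensity have an invariant matching with $r-b\in\mathcal C$ for every edge $(r,b)$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, we may assume that $\mathcal C$ contains the open first quadrant. Let $U$ be uniform in $[0,1]$ and independent of the points. For $j\in\mathbb Z$, consider the blue points in $\R\times[U+j,U+j+1)$ together with the red points in $\R\times[U+j+1,U+j+2)$. Order them by first coordinate, and read blue as an opening bracket and red as a closing bracket. By recurrence of simple random walk, every bracket almost surely has a partner. Doing this for all $j$ gives an invariant matching in which both coordinates of $r-b$ are positive.
\end{proof}

\begin{theorem}\label{thm:poisson}
Let $R$ and $B$ be independent Poisson processes of equal intensity in a normed plane.
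\begin{enumerate}
\item An invariant minimal matching exists if and only if the norm is not strictly convex.
\item For every $\Lambda>1$, an invariant $\Lambda$-minimal matching exists.
\item For no $\Lambda\geq1$ is there a $\Lambda$-minimal perfect matching that is a measurable function of $(R,B)$ commuting with translations and with $x\mapsto-x$.
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling, we may assume that the intensity is one. By Examples~\ref{ex:poisson}, the pair is admissible and in general position, and $\En=\infty$. Theorem~\ref{thm:criterion} gives the nonexistence statement in (1). A matching as in (3) would inherit ergodicity and symmetry from $(R,B)$, so Theorem~\ref{thm:symmetry} gives (3).

For existence, let $\norm{\xi}_*=1$ and consider the convex cone
\[
\mathcal C=\{x:\Lambda\,\xi\cdot x\geq\norm{x}\}.
\]
If $\Lambda>1$, it has nonempty interior. If the unit sphere contains a segment, the same is true for $\Lambda=1$ when $\xi$ is chosen to equal $1$ on that segment. In either case, Lemma~\ref{lem:cone} gives an invariant matching for which $u(x)=\Lambda\,\xi\cdot x$ is a $\Lambda$-potential. This matching is $\Lambda$-minimal by Proposition~\ref{prop:potential}.
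\end{proof}

\begin{corollary}
Two independent Poisson processes of equal intensity in the Euclidean plane have no translation-invariant minimal matching.
\end{corollary}

\end{document}
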